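\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ex}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\op}{\mathrm{op}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vr}{\operatorname{Var}}
\newcommand{\cut}{\mathsf{cut}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\tX}{\widetilde X}

\title{Local Limit Theorems for Quadratic Chaos}
\author{Claude}
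\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $T_n=\sum_{\{u,v\}\in E(G_n)}X_uX_v$, where $G_n$ is a graph with $m$ edges and the $X_u$ are i.i.d.\ with mean $0$ and variance $1$. The weak limits of $T_n/\sqrt m$ were classified by Bhattacharya, Das, Mukherjee, and Mukherjee. We show that these limits also govern $T_n$ on intervals of bounded length. For graphs of any density with maximum degree at most $m^{1-c}$, and for every law of the $X_u$, weak convergence implies a local limit theorem, unless the limit is a finite combination of chi-squares. Neither restriction can be dropped. We also prove the optimal anticoncentration bound $O(m^{-1/2})$, a fourth moment theorem for the point probabilities of a random cut, and an asymptotic formula for the probability that a random induced subgraph has exactly $t$ edges. This formula applies to all Ramsey graphs, for which Kwan, Sah, Sauermann, and Sawhney found the order of magnitude in their proof of the Erd\H os--McKay conjecture. The proofs carry out the circle method on a general graph, through a Weyl inequality that uses only the degrees and the tail of the spectrum.
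\end{abstract}

\maketitle

\section{Introduction}

Let $G_n$ be a simple graph on $n$ vertices with adjacency matrix $A$, degrees $d_u$, maximum degree $\Delta$, and $m=m_n$ edges, where $m\to\infty$. If $X_1,\ldots,X_n$ are i.i.d.\ with a distribution $F$ of mean $0$ and variance $1$, then the $F$-{\it quadratic chaos} on $G_n$ and its standardization are
\begin{equation}\label{eq:T}
T_n=\sum_{\{u,v\}\in E(G_n)}X_uX_v,\qquad S_n=\frac{T_n}{\sqrt m}.
\end{equation}

The weak limits of $S_n$ are well understood. Conditions for asymptotic normality were given by de Jong \cite{dJ}, among others. Bhattacharya, Das, Mukherjee, and Mukherjee \cite{BDMM} proved that every limit is a sum $Q_1+Q_2+Q_3$ of independent terms. Here $Q_1$ is a normal variance mixture, produced by the vertices with degree of order $m$, $Q_2$ is Gaussian, and $Q_3$ is a weighted sum of centered chi-squares. Herry, Malicet, and Poly \cite{HMP} then described the limits of polynomials of any bounded degree.

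These theorems locate $T_n$ only within windows of length of order $\sqrt m$. They do not give the probability of a single value, which is the natural quantity when $T_n$ counts something. For instance, if $F$ is the Rademacher distribution, then $T_n=m-2\,\cut_n$, where $\cut_n$ is the number of edges across a uniformly random bipartition. Three examples with this $F$ show what can happen at the finest scale.
\begin{enumerate}
\item[(1)] If $G_n$ is a perfect matching, then $\cut_n$ is binomial, and its point probabilities follow the Gaussian density.
\item[(2)] If $G_n$ is complete, then $T_n=\frac12(\sum_uX_u)^2-\frac n2$. The values of $T_n$ are confined to a sparse set, and the largest atoms have size of order $m^{-1/4}$ rather than $m^{-1/2}$.
\item[(3)] If $G_n$ is a disjoint union of $r$ copies of $K_{2,N}$ with $r\to\infty$, then $S_n$ is asymptotically normal. Nevertheless $\Pr(T_n=0)\ge2^{-r}$, which may decay arbitrarily slowly.
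\end{enumerate}

So low rank and very large degrees can each destroy a local limit theorem. This leads to the question: {\it Is there any other obstruction?} We show that there is none, for graphs of any density and for every $F$ (Theorem \ref{thm:llt}). Under a quantitative form of the same conditions we prove the optimal bound on the atoms of $T_n$ (Theorem \ref{thm:anti}). It follows that the fourth moment phenomenon extends to point probabilities (Corollary \ref{cor:cut}). The method also tolerates a dominant linear term, and this yields an asymptotic formula for the number of edges in a random induced subgraph (Theorem \ref{thm:edge}).

\subsection{Local Limit of $F$-Quadratic Chaos}

We measure the two obstructions as follows.

\begin{definition}
For a graph $H$ with adjacency eigenvalues $|\lambda_1|\ge|\lambda_2|\ge\cdots$, let
$$\tau_K(H):=\sum_{j>K}\lambda_j^2 .$$
This is the squared Frobenius distance from the adjacency matrix to the matrices of rank at most $K$. For a graph $G$ with $m$ edges and $c\in(0,1)$, let $G^{(c)}$ be the subgraph induced by the vertices of degree at most $m^{1-c}$.
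\end{definition}

\begin{assumption}[Rank condition]\label{as}
There is a $c\in(0,1)$ such that, for every fixed $K$,
$$\liminf_{n\to\infty}\frac{\tau_K(G_n^{(c)})}{m}>0 .$$
\end{assumption}

The lower limit is allowed to tend to $0$ as $K$ grows. Recall that $F$ is {\it lattice with span $h$} if $h$ is the largest number such that $F$ is supported on $\alpha+h\Z$ for some $\alpha$. Put $\Lambda(x):=\max\{0,1-|x|\}$. The main result is the analogue for quadratic chaos of the local theorems of Gnedenko and Stone for sums (see \cite{Pet,Sto}).

\begin{theorem}\label{thm:llt}
Let $F$ have mean $0$ and variance $1$. Suppose that Assumption \ref{as} holds and that $S_n$ converges in distribution to $Q$. Then $Q$ has a bounded continuous density $f$, and the following hold.
\begin{enumerate}
\item[$(1)$] If $F$ is lattice with span $h$, then
$$\sup_{t\in\R}\Big|\sqrt m\,\Ex\Big[\Lambda\Big(\frac{T_n-t}{h^2}\Big)\Big]-h^2f\Big(\frac t{\sqrt m}\Big)\Big|\to0 .$$
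In particular, if such an $F$ is supported on $h\Z$, then
$$\sup_{t\in h^2\Z}\Big|\sqrt m\,\Pr(T_n=t)-h^2f\Big(\frac t{\sqrt m}\Big)\Big|\to0 .$$
\item[$(2)$] If $F$ is not lattice, then for every $a>0$,
$$\sup_{t\in\R}\Big|\sqrt m\,\Pr(t\le T_n\le t+a)-af\Big(\frac t{\sqrt m}\Big)\Big|\to0 .$$
\end{enumerate}
\end{theorem}

\begin{remark}
Suppose that $\Delta\le m^{1-c}$, and pass to a subsequence along which $\lambda_j/\sqrt m\to\rho_j$ for all $j$. By \cite{BDMM}, $Q_1=0$, $\vr[Q_2]=1-\frac12\sum_j\rho_j^2$, and $Q_3=\frac12\sum_j\rho_j(Z_j^2-1)$ with independent standard Gaussians $Z_j$. Also
$$\tau_K(G_n)/m\to2\vr[Q_2]+\sum_{j>K}\rho_j^2 .$$
Hence for such graphs {\it weak convergence implies local convergence unless the limit is a finite combination of chi-squares}. Section \ref{sec:ex} shows that this exception is needed, and that $c$ cannot be replaced by any sequence tending to $0$.
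\end{remark}

The proof, in Sections \ref{sec:weyl} and \ref{sec:pf}, shows that the characteristic function of $T_n$ behaves like a high power of a classical Weyl sum. It is small except near rationals with small denominators, and the total contribution of those rationals can be controlled. Finite rank already suffices for an upper bound of the correct order.

\begin{theorem}\label{thm:anti}
For every $c\in(0,1)$ there is an integer $K$ with the following property. Let $F$ be any non-degenerate distribution, let $\delta>0$, and suppose $\tau_K(G_n^{(c)})\ge\delta m$. Then for all real $\ell_1,\ldots,\ell_n$,
$$\sup_{t\in\R}\Pr\Big(t\le T_n+\sum_u\ell_uX_u\le t+1\Big)\le\frac{C(F,c,\delta)}{\sqrt m}.$$
\end{theorem}

When $F$ has mean $0$ and finite variance and $\ell=0$, Chebyshev's inequality shows that the order $m^{-1/2}$ is optimal.

\begin{remark}
For a dense graph the bound in Theorem \ref{thm:anti} is $O(1/n)$. The optimal Littlewood--Offord theorems \cite{Gre,KS2} make no rank assumption and give $O(n^{-1/2})$. Bounds of order $n^{-1+\e}$ were obtained by Costello \cite{Cos} for bilinear forms, and by Kwan and Sauermann \cite{KS1} for dense quadratic forms far from low rank. Bentkus and G\"otze \cite{BG} proved $O(1/n)$ approximations for a fixed quadratic form of a sum of i.i.d.\ vectors, and G\"otze and Tikhomirov \cite{GT} treated general coefficient matrices with sufficiently many large eigenvalues. Local limit theorems are also known for subgraph counts in random graphs \cite{GK,SS}, which are particular, highly symmetric polynomials. We know of no earlier local limit theorem for \eqref{eq:T} on graphs of arbitrary density.
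\end{remark}

\subsection{Random Cuts: The Local Fourth Moment Phenomenon}

Let $\varphi_\rho$ be the density of $N(0,\rho^2)$, and let $\varphi=\varphi_1$. If all degrees are even, then every cut has even size. We set $\kappa_n=2$ in this case and $\kappa_n=1$ otherwise.

\begin{corollary}\label{cor:cut}
Let $F$ be Rademacher, and suppose $\Delta\le m^{1-c}$ for some $c>0$. The following are equivalent.
\begin{enumerate}
\item[(a)] The number of $4$-cycles in $G_n$ is $o(m^2)$.
\item[(b)] $\Ex[S_n^4]\to3$.
\item[(c)] $S_n$ converges in distribution to $N(0,1)$.
\item[(d)] Uniformly in $j\in\kappa_n\Z$,
$$\Pr(\cut_n=j)=\frac{2\kappa_n}{\sqrt m}\,\varphi\Big(\frac{2j-m}{\sqrt m}\Big)+o\Big(\frac1{\sqrt m}\Big).$$
\end{enumerate}
\end{corollary}

The equivalence of (a), (b), and (c) is from \cite{BDM,BDMM} and holds without the degree bound. The new statement is (d).

\subsection{Random Induced Subgraphs}

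Fix $p\in(0,1)$. Let $U$ contain each vertex independently with probability $p$, and let $Y_n$ be the number of edges of $G_n$ inside $U$. In this subsection $X_u=\mathbf 1\{u\in U\}-p$. For a real symmetric matrix $B$ with zero diagonal, put
\begin{equation}\label{eq:YB}
Y_B:=p^2m+p\sum_ud_uX_u+\tfrac12X^\top BX .
\end{equation}
Then $Y_n=Y_A$, and $s_n^2:=\vr[Y_n]\asymp\sum_ud_u^2$. The linear term is usually much larger than the quadratic one, so the bound $m^{-1/2}$ is no longer of the right order.

\begin{theorem}\label{thm:edge}
Suppose $\Delta\le C_0\sqrt m$ for a constant $C_0\ge1$, and let $\delta\in(0,1)$.
\begin{enumerate}
\item[$(1)$] There is an absolute constant $K$ such that $\tau_K(G_n)\ge\delta m$ implies
$$\max_t\Pr(Y_n=t)\lesssim_{p,C_0,\delta}1/s_n .$$
\item[$(2)$] Suppose there are symmetric matrices $B_n$ with zero diagonal such that
\begin{equation}\label{eq:B}
\|A-B_n\|_{\op}=o(\sqrt m)\qquad\text{and}\qquad\|B_n\|_F^2\le(1-\delta)\|A\|_F^2 .
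\end{equation}
Let $\rho_n^2:=\vr[Y_A]-\vr[Y_{B_n}]$. Then, uniformly in $t\in\Z$,
\begin{equation}\label{eq:formula}
\Pr(Y_n=t)=\Ex\big[\varphi_{\rho_n}(t-Y_{B_n})\big]+o(1/s_n).
\end{equation}
Moreover, for each fixed $a>0$, we have $\Pr(Y_n=t)\asymp1/s_n$ uniformly over the integers $t$ with $|t-p^2m|\le as_n$.
\item[$(3)$] If $\Delta=o(\sqrt m)$, then $\Pr(Y_n=t)=\varphi_{s_n}(t-p^2m)+o(1/s_n)$ uniformly in $t\in\Z$.
\end{enumerate}
\end{theorem}

The degree bound holds for all dense graphs and for all regular graphs. One should think of $B_n$ as the top of the spectrum of $A$. Formula \eqref{eq:formula} then says that the rest of the spectrum may be replaced by an independent Gaussian, even at the level of point probabilities.

A graph on $n$ vertices is $C$-{\it Ramsey} if it has no clique or independent set of size $C\log_2n$.

\begin{corollary}\label{cor:ramsey}
Fix $C>0$ and suppose that each $G_n$ is $C$-Ramsey. Then \eqref{eq:B} holds for some $\delta=\delta(C)$ and some matrices $B_n$. Consequently Theorem \ref{thm:edge}~$(2)$ applies, with $s_n\asymp n^{3/2}$.
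\end{corollary}

\begin{remark}
Kwan, Sah, Sauermann, and Sawhney \cite{KSSS} proved that in a Ramsey graph the probabilities $\Pr(Y_n=t)$ are $O(n^{-3/2})$, and that they have exactly this order within $O(n^{3/2})$ of the mean. They deduced the Erd\H os--McKay conjecture from this. They also observed that the local {\it central} limit theorem can fail. For fixed $p$, Theorem \ref{thm:edge} strengthens their two-sided bound to an asymptotic formula and extends it from Ramsey graphs to graphs of any density. Our proof does not use their results.
\end{remark}

\subsection{Asymptotic Notation}

We write $a\lesssim b$ if $a\le Cb$ for a constant $C$ that does not depend on the graph, and $a\asymp b$ if $a\lesssim b\lesssim a$. The constants may depend on parameters that have been declared fixed. We put $e(x)=e^{2\pi ix}$. For $x\in\R$, $\|x\|$ is the distance from $x$ to the nearest integer. The Euclidean norm of a vector is $|\cdot|$, and $\|\cdot\|_{\op}$ and $\|\cdot\|_F$ are the operator and Frobenius norms. The neighborhood of a vertex $u$ is $N(u)$.

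\subsection*{Organization}

Section \ref{sec:ex} contains examples. Section \ref{sec:weyl} proves the Weyl inequality. Theorem \ref{thm:llt}, Theorem \ref{thm:anti}, and Corollary \ref{cor:cut} are derived from it in Section \ref{sec:pf}, and Theorem \ref{thm:edge} and Corollary \ref{cor:ramsey} in Section \ref{sec:edge}. Section \ref{sec:open} lists open problems. Two technical lemmas are proved in Appendix \ref{sec:app}.

\section{Examples}\label{sec:ex}

The first two examples, in which $F$ is Rademacher, show that the hypotheses are sharp.

\begin{example}[Finite rank]
Let $G_n$ be a disjoint union of $r$ cliques of odd size $N\to\infty$, with $r$ fixed. All degrees are even, and $\cut_n=\sum_{i\le r}Z_i(N-Z_i)$ with independent $\mathrm{Bin}(N,\frac12)$ variables $Z_i$. Each $Z_i$ is asymptotically uniform modulo $3$, so evaluating a Gauss sum gives
$$|\Ex[e(\cut_n/3)]|\to3^{-r/2}.$$
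A local limit theorem would force $\cut_n$ to be asymptotically uniform modulo $3$. It therefore fails for every $r$, and no single value of $K$ suffices in Assumption \ref{as}.
\end{example}

\begin{example}[Large degrees]
Let $G_n$ be a disjoint union of $r$ copies of $K_{a,N}$, with $a\le N$ even and $r\to\infty$. Then $\Delta=m/(ra)$ and $\|A\|_{\op}^2=m/r$, and $S_n$ is asymptotically normal. If the signs on each small side sum to zero, then $T_n=0$. Hence $\Pr(T_n=0)\ge(2a)^{-r/2}$.

Given any sequence $c_n\to0$, choose $a\ge m^{c_n}$ with $a=m^{o(1)}$, and let $r$ grow slowly. Then $\Delta\le m^{1-c_n}$, while $\Pr(T_n=0)=m^{-o(1)}$. So Theorems \ref{thm:llt} and \ref{thm:anti} both fail with $c_n$ in place of $c$.
\end{example}

\begin{example}[Non-Gaussian local limits]
Let $G_n$ be an Erd\H os--R\'enyi graph with fixed edge probability $\gamma\in(0,1)$. Almost surely $\tau_K(G_n)/m\to2(1-\gamma)$ for each $K\ge1$. Theorem \ref{thm:llt} applies, and $f$ is the density of the independent sum $N(0,1-\gamma)+\sqrt{\gamma/2}\,(\chi_1^2-1)$ found in \cite{BDMM}.

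Now add a disjoint star with $n^2$ edges. The center of the star does not belong to $G_n^{(1/3)}$, and Assumption \ref{as} still holds. We obtain a local limit theorem in which $Q_1$, $Q_2$, and $Q_3$ are all present.
\end{example}

\begin{example}[Oscillating edge counts]
Let $G_n$ be regular of degree $\gamma_n(n-1)$, with $\gamma_n\to\gamma\in(0,1)$ and all other eigenvalues $o(n)$. Paley graphs are an example. Let $B_n$ have all off-diagonal entries equal to $\gamma_n$. Then \eqref{eq:B} holds and $Y_{B_n}=\gamma_n\binom{|U|}2$, so \eqref{eq:formula} becomes
$$\Pr(Y_n=t)=\sum_{j=0}^n\binom njp^j(1-p)^{n-j}\,\varphi_{\rho_n}\Big(t-\gamma_n\binom j2\Big)+o(n^{-3/2}),$$
where $\rho_n^2=p^2(1-p)^2\gamma_n(1-\gamma_n)\binom n2$. The Gaussian bumps have width and spacing both of order $n$. Thus the point probabilities oscillate by a constant factor around the normal density. By contrast, Theorem \ref{thm:edge}~(3) gives the local central limit theorem for every regular graph of degree $o(n)$.
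\end{example}

\section{A Weyl Inequality for Graphs}\label{sec:weyl}

In this section $F$ is any fixed non-degenerate distribution. Let $\widehat F(x)=\Ex[e(xX_1)]$, let $\tX$ be the difference of two independent copies of $X_1$, and put
$$\psi(x):=1-|\widehat F(x)|^2=\tfrac12\Ex|1-e(x\tX)|^2 .$$
For $x,y\in\R$ and $j\in\Z$ we have
\begin{equation}\label{eq:psi}
|\widehat F(x)|\le e^{-\psi(x)/2},\qquad\psi(x\pm y)\le2\psi(x)+2\psi(y),\qquad\psi(jx)\le j^2\psi(x).
\end{equation}
There are also a constant $c_0>0$ and a probability measure $\nu$ on a compact subset of $(0,\infty)$ with
\begin{equation}\label{eq:nu}
\psi(x)\ge c_0\int\|\zeta x\|^2\,\nu(d\zeta)\qquad(x\in\R).
\end{equation}
Indeed, one can condition $|\tX|$ to lie in a suitable compact interval. If $F$ is lattice with span $1$, then $\psi(x)\gtrsim\|x\|^2$, and we take $\nu=\delta_1$.

Call $I=[-M,M]$ {\it admissible} if $\Ex[\psi(\theta\tX)]>0$ for all $\theta\in I\setminus\{0\}$. Every such interval is admissible when $F$ is not lattice. When $F$ has span $h$, the choice $M=1/(2h^2)$ is admissible. Fix an admissible $I$.

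For a graph $G$ with $m$ edges and quadratic chaos $T$, define
$$\Phi_G(\theta):=\sup_{\ell}\Big|\Ex\Big[e\Big(\theta T+\sum_u\ell_uX_u\Big)\Big]\Big|,$$
where the supremum is over all real vectors $\ell$. This function is unchanged when $F$ is translated, and it is $1$-periodic when $F$ has span $1$. Closeness to rationals is measured by
$$W(\alpha):=\min_{a\in\Z,\ q\ge1}\Big(q+\sqrt m\,\Big|\alpha-\frac aq\Big|\Big),\qquad\omega(\theta):=\iint\frac{\nu(d\zeta)\,\nu(d\zeta')}{W(\zeta\zeta'\theta)} .$$

\begin{proposition}\label{p:weyl}
Fix $c,\delta\in(0,1)$ and an integer $k\ge1$, and put $K=4^k$. Suppose that $G$ has $m\ge m_0$ edges and $\tau_K(G^{(c)})\ge\delta m$. Then, for $\theta\in I$:
\begin{enumerate}
\item[$(1)$] $\Phi_G(\theta)\le C\big(\omega(\theta)+m^{-c/8}\big)^k$;
\item[$(2)$] $\Phi_G(\theta)\le e^{-c_1k}$ whenever $|\theta|\ge C/\sqrt m$.
\end{enumerate}
Here $C$ and $m_0$ depend on $F,I,c,\delta,k$, while $c_1>0$ depends only on $F$ and $I$.
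\end{proposition}

We will compare $\Phi_G$ with a one-dimensional quantity. Let $Z_N$ be a sum of $N$ independent copies of $\tX$, and put
$$\Theta(\theta;w,N):=\sup_{z\in\R}\Ex\big[\exp\big(-w\,\psi(\theta Z_N+z)\big)\big].$$
This is essentially a bilinear exponential sum over a box with sides $\sqrt w$ and $\sqrt N$. The following estimates are proved in Appendix \ref{sec:app}.

\begin{lemma}\label{l:one}
Let $\theta\in I$.
\begin{enumerate}
\item[$(1)$] If $w,N\ge1$, then $\Theta(\theta;w,N)\le\exp(-c_1\min\{1,wN\theta^2\})$, with $c_1=c_1(F,I)>0$.
\item[$(2)$] Fix $c,\e\in(0,1)$. If $w,N\ge\e m^{c/2}$, $wN\ge\e m$, and $m$ is large, then $\Theta(\theta;w,N)\lesssim\omega(\theta)+m^{-c/8}$.
\end{enumerate}
\end{lemma}

The proof of Proposition \ref{p:weyl} has four steps.
\begin{enumerate}
\item Decoupling bounds $\Phi_G^2$ by the expectation of a product over the rows of a bipartite subgraph (Section \ref{sec:dec}).
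\item If many edges meet vertices of low degree, a generalized H\"older inequality finishes the proof (Section \ref{sec:low}).
\item Otherwise we sample $K$ very different rows, with probabilities proportional to their degrees. By Jensen's inequality, a sampled row $u$ can be given weight of order $m/d_u$ (Section \ref{sec:sample}).
\item Differences of the sampled rows form a triangular system, which factors into $2k$ copies of $\Theta$ (Section \ref{sec:tri}). Each copy has $w\gtrsim m/d$ and $N\gtrsim d$ for some degree $d$. So $wN\gtrsim m$, whatever the degrees are.
\end{enumerate}
The first step is the standard Weyl differencing of \cite{CTV,Go}. Tuples of independent rows go back to Hal\'asz \cite{Hal}, and rows in triangular position were used for Ramsey graphs in \cite{KSSS}. The sampling rule is the length-squared rule of \cite{FKV}. The weights in the third step are what allow us to reach the scale $1/\sqrt m$ without any loss.

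\subsection{Decoupling}\label{sec:dec}

Conditioning on the variables outside $G^{(c)}$ changes only the linear and constant terms. Hence $\Phi_G\le\Phi_{G^{(c)}}$. In the rest of this section, degrees and neighborhoods refer to $G^{(c)}$, and its isolated vertices are discarded. There are then at most $2m$ vertices, $\sum_ud_u\le2m$, and $d_u\le m^{1-c}$.

Let $V_1\cup V_2$ be any partition of the vertices. For $u\in V_1$, put $y_u:=\sum_{v\in N(u)\cap V_2}\tX_v$, where the $\tX_v$ are independent copies of $\tX$. Apply the Cauchy--Schwarz inequality to the expectation over $(X_u)_{u\in V_1}$. This removes all terms that involve only $V_1$, and it introduces two independent copies of $(X_v)_{v\in V_2}$. For fixed values of these copies, the remaining phase is affine in $(X_u)_{u\in V_1}$, with coefficients distributed as $(\theta y_u)_{u\in V_1}$. Therefore
\begin{equation}\label{eq:dec}
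\Phi_G(\theta)^2\le\Ex\Big[\prod_{u\in V_1}|\widehat F(\theta y_u)|\Big]\le\Ex\Big[\exp\Big(-\frac12\sum_{u\in V_1}\psi(\theta y_u)\Big)\Big].
\end{equation}

\subsection{Vertices of Low Degree}\label{sec:low}

Call $u$ {\it low} if $d_u\le m^{c/2}$. Suppose first that the degrees of the low vertices sum to at least $\delta m/4$. Write $N_u=|N(u)\cap V_2|$. By considering a random partition, we can choose one for which the set $V_1'$ of low vertices $u\in V_1$ with $N_u\ge1$ satisfies $\sum_{u\in V_1'}N_u\ge\delta m/16$.

We use Finner's inequality \cite{Fin}: if $f_i\ge0$ are functions of independent variables, and each variable is an argument of at most $D\ge1$ of them, then $\Ex\prod_if_i\le\prod_i(\Ex f_i^D)^{1/D}$. Here we may take $D=m^{1-c}$. By \eqref{eq:dec} and Lemma \ref{l:one}~(1),
$$\Phi_G(\theta)^2\le\prod_{u\in V_1'}\Theta(\theta;D/2,N_u)^{1/D}\le\exp\Big(-c_1\sum_{u\in V_1'}\min\Big\{\frac1D,\frac{N_u\theta^2}2\Big\}\Big).$$
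Since $N_u\le m^{c/2}$, each minimum is at least $\frac12N_u\min\{m^{c/2-1},\theta^2\}$. Thus
$$\Phi_G(\theta)^2\le\exp\Big(-\frac{c_1\delta}{32}\min\{m^{c/2},m\theta^2\}\Big).$$
This implies part (2) of Proposition \ref{p:weyl}. It also implies part (1), because taking $a=0$ and $q=1$ in the definition of $W$ gives $\omega(\theta)\gtrsim(1+\sqrt m|\theta|)^{-1}$.

\subsection{Sampling Rows}\label{sec:sample}

From now on the degrees of the low vertices sum to less than $\delta m/4$. Given a list of vertices $u_1,\ldots,u_j$ with $0\le j<K$, call $u$ {\it new} for this list if $u$ is not low and
$$|N(u)\triangle N(u_i)|\ge\delta d_u/4\qquad\text{for all }i\le j .$$
In the adjacency matrix, replace each low or new row by zero. Replace every other row by the nearest of the rows $u_1,\ldots,u_j$. The resulting matrix has rank less than $K$, so
$$\delta m\le\tau_K(G^{(c)})\le\frac{\delta m}4+\sum_{u\text{ new}}d_u+\frac\delta4\cdot2m .$$
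Hence the degrees of the new vertices sum to at least $\delta m/4$.

For large $m$ there is a partition $V_1\cup V_2$ with the following two properties.
\begin{itemize}
\item[(P1)] For every list, the degrees of the new vertices in $V_1$ sum to at least $\delta m/12$.
\item[(P2)] Whenever $|N(u)\triangle N(u')|\ge\delta m^{c/2}/8$, at least a third of $N(u)\triangle N(u')$ lies in $V_2$.
\end{itemize}
To see this, choose the partition uniformly at random. By Hoeffding's inequality and the bound $d_u\le m^{1-c}$, (P1) fails for a given list with probability at most $\exp(-\delta m^c/72)$. Similarly, (P2) fails for a given pair with probability at most $\exp(-\delta m^{c/2}/144)$. There are only polynomially many lists and pairs. Fix a partition with both properties.

Now sample $u_1,\ldots,u_K$ one at a time. Each is drawn from the vertices of $V_1$ that are new for the preceding list, with probability proportional to the degree. Write $\mathbf P$ and $\mathbf E$ for this randomness. By (P1), $\mathbf P(u_j=u)\le12d_u/(\delta m)$. So if we put
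$$\alpha_j:=\frac{\delta m}{24Kd_{u_j}},$$
then for any values of the $y_u$,
$$\mathbf E\Big[\sum_{j=1}^K\alpha_j\psi(\theta y_{u_j})\Big]\le\frac12\sum_{u\in V_1}\psi(\theta y_u).$$
Inserting this into \eqref{eq:dec} and applying Jensen's inequality gives
\begin{equation}\label{eq:amp}
\Phi_G(\theta)^2\le\mathbf E\,\Ex\Big[\exp\Big(-\sum_{j=1}^K\alpha_j\psi(\theta y_{u_j})\Big)\Big].
\end{equation}

For $i<j$, the set $N(u_i)\triangle N(u_j)$ has size at least $\delta d_{u_j}/4$, and also at least $d_{u_i}-d_{u_j}$. Its size is therefore at least $\frac\delta8\max\{d_{u_i},d_{u_j}\}$. By (P2),
\begin{equation}\label{eq:sep}
|(N(u_i)\triangle N(u_j))\cap V_2|\ge\frac\delta{24}\max\{d_{u_i},d_{u_j}\}\qquad(i\ne j).
\end{equation}

\subsection{Completing the Proof of Proposition \ref{p:weyl}}\label{sec:tri}

Fix the sample. Divide $V_2$ into at most $2^K$ {\it atoms} according to adjacency to $u_1,\ldots,u_K$. Start with $J_1=\{1,\ldots,K\}$, and do the following for $r=1,\ldots,2k$.
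\begin{itemize}
\item Choose distinct $i_r,j_r\in J_r$, and put $\bar d_r=\max\{d_{u_{i_r}},d_{u_{j_r}}\}$.
\item Using \eqref{eq:sep}, choose an atom $R_r\subseteq N(u_{i_r})\triangle N(u_{j_r})$ of size $N_r\ge2^{-K}\delta\bar d_r/24$.
\item Split $J_r$ into two parts according to whether $u_j$ is adjacent to $R_r$, and let $J_{r+1}$ be the larger part.
\end{itemize}
This is possible because $|J_r|\ge2^{2k-r+1}\ge2$.

Put $x_r:=y_{u_{i_r}}-y_{u_{j_r}}$. The sum $\sum_{v\in R_r}\tX_v$ occurs in $x_r$ with coefficient $\pm1$. If $r'>r$, then $i_{r'},j_{r'}\in J_{r+1}$, so $x_{r'}$ involves no variable from $R_r$. In particular, the atoms $R_r$ are distinct.

Let $w_r:=\min\{\alpha_{i_r},\alpha_{j_r}\}/(4k)$. By \eqref{eq:psi},
$$\sum_{r=1}^{2k}w_r\psi(\theta x_r)\le\sum_{j=1}^K\alpha_j\psi(\theta y_{u_j}).$$
Integrate out the variables in $R_1$, then those in $R_2$, and so on. At stage $r$ only the factor containing $x_r$ depends on the variables being integrated. Hence the inner expectation in \eqref{eq:amp} is at most
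$$\prod_{r=1}^{2k}\Theta(\theta;w_r,N_r).$$

Finally, $w_r\asymp m/\bar d_r$, $N_r\gtrsim\bar d_r$, and $m^{c/2}<\bar d_r\le m^{1-c}$. Therefore $w_r\gtrsim m^c$, $N_r\gtrsim m^{c/2}$, and $w_rN_r\gtrsim m$, uniformly over all samples. Parts (2) and (1) of Lemma \ref{l:one} now give parts (1) and (2) of the proposition, respectively. \qed

\section{Proofs of Theorem \ref{thm:llt}, Theorem \ref{thm:anti}, and Corollary \ref{cor:cut}}\label{sec:pf}

The minimizing fraction in the definition of $W(\alpha)$ lies within $\frac12$ of $\alpha$. So for $\alpha$ in a bounded interval, only $O(q)$ numerators occur with each denominator $q$. Using also Jensen's inequality for $\nu$, we get for $k\ge4$
\begin{equation}\label{eq:int}
\int_I\omega(\theta)^k\,d\theta\lesssim\sum_{q\ge1}q\int_\R\frac{d\beta}{(q+\sqrt m|\beta|)^k}\lesssim\frac1{\sqrt m}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:anti}]
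Take $k=\lceil4/c\rceil$ and $K=4^k$. We may assume that $\delta<1$ and $m\ge m_0$. Proposition \ref{p:weyl}~(1) and \eqref{eq:int} give $\int_I\Phi_{G_n}\lesssim m^{-1/2}$. Esseen's inequality \cite[Chapter III]{Pet} states that every random variable $Y$ satisfies
$$\sup_t\Pr(t\le Y\le t+1)\lesssim_I\int_I|\Ex[e(\theta Y)]|\,d\theta .$$
Applying it to $Y=T_n+\sum_u\ell_uX_u$ completes the proof.
\end{proof}

\begin{lemma}\label{l:tail}
Under Assumption \ref{as},
$$\lim_{L\to\infty}\limsup_{n\to\infty}\ \sqrt m\int_{\theta\in I,\ |\theta|\ge L/\sqrt m}\Phi_{G_n}(\theta)\,d\theta=0 .$$
\end{lemma}

\begin{proof}
Proposition \ref{p:weyl}~(1) with $k=2\lceil4/c\rceil$, together with \eqref{eq:int}, gives $\int_I\Phi_{G_n}^{1/2}\lesssim m^{-1/2}$. Now apply part (2) of the proposition with an arbitrary $k$. For $L$ and $n$ large, it shows that $\Phi_{G_n}^{1/2}\le e^{-c_1k/2}$ on the range of integration. The product of the two bounds proves the lemma, since $k$ is arbitrary.
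\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:llt}]
The characteristic function of $S_n$ converges to that of $Q$ uniformly on compact sets. By Lemma \ref{l:tail} and Fatou's lemma the latter is integrable, so $Q$ has a bounded continuous density $f$.

Let $g(y)=\int\widehat g(\theta)e(\theta y)\,d\theta$, where $\widehat g$ is continuous and integrable. Then
$$\sqrt m\,\Ex[g(T_n-t)]=\int\widehat g(x/\sqrt m)\,\Ex[e(xS_n)]\,e(-xt/\sqrt m)\,dx .$$
Split the integral at $|x|=L$. We find that
\begin{equation}\label{eq:g}
\sup_t\big|\sqrt m\,\Ex[g(T_n-t)]-\widehat g(0)f(t/\sqrt m)\big|\to0,
\end{equation}
provided that
\begin{equation}\label{eq:gtail}
\lim_{L\to\infty}\limsup_{n\to\infty}\sqrt m\int_{|\theta|\ge L/\sqrt m}|\widehat g(\theta)|\,\Phi_{G_n}(\theta)\,d\theta=0 .
\end{equation}

Suppose that $F$ is not lattice. By Lemma \ref{l:tail}, \eqref{eq:gtail} holds whenever $\widehat g$ has compact support. Selberg's functions \cite{Vaa} satisfy $g_-\le\mathbf 1_{[0,a]}\le g_+$, where $\widehat g_\pm$ are continuous, supported in $[-M,M]$, and $\widehat g_\pm(0)=a\pm1/M$. Apply \eqref{eq:g} to $g_\pm$ and let $M\to\infty$. This proves (2).

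Suppose that $F$ is lattice. The argument above does not use the value of the variance, so we may divide the $X_u$ by $h$ and assume that the span is $1$. Take $I=[-\frac12,\frac12]$ and $g=\Lambda$. Then $\widehat g(\theta)=\sin^2(\pi\theta)/(\pi\theta)^2$ and $\sum_{j\in\Z}\widehat g(\theta+j)=1$. Since $\Phi_{G_n}$ is $1$-periodic, the integral in \eqref{eq:gtail} is at most
$$\int_{\theta\in I,\ |\theta|\ge L/\sqrt m}\Phi_{G_n}(\theta)\,d\theta+\int_{|\theta|\le L/\sqrt m}(1-\widehat g(\theta))\,d\theta .$$
The first term is controlled by Lemma \ref{l:tail}, and the second is $o(m^{-1/2})$. This proves the first claim of (1). The second claim follows because $\Lambda(j)=\mathbf 1\{j=0\}$ for integers $j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cut}]
Summing (d) over intervals gives (c). Since (a), (b), and (c) are equivalent by \cite{BDM,BDMM}, it remains to deduce (d) from them.

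The trace of $A^4$ is at most $2\sum_ud_u^2$ plus eight times the number of $4$-cycles. This is $o(m^2)$, so $\|A\|_{\op}=o(\sqrt m)$ and Assumption \ref{as} holds.

Put $\xi_u=(1+X_u)/2$, and define $\Phi_{G_n}$ using the law of $\xi_u$, which has span $1$. We have
$$\cut_n=\sum_ud_u\xi_u-2\sum_{\{u,v\}\in E(G_n)}\xi_u\xi_v .$$
So $\chi(\theta):=\Ex[e(\theta\,\cut_n)]$ satisfies $|\chi(\theta)|\le\Phi_{G_n}(2\theta)$. Consider the inversion formula
$$\Pr(\cut_n=j)=\int_{\R/\Z}\chi(\theta)e(-j\theta)\,d\theta .$$
By Lemma \ref{l:tail}, only the arcs of radius $L/\sqrt m$ around $0$ and $\frac12$ matter. By (c), the arc around $0$ contributes the main term of (d) with $\kappa_n$ replaced by $1$.

If all degrees are even, then $\chi(\theta+\frac12)=\chi(\theta)$, and the second arc makes the same contribution for even $j$. Otherwise let $u$ have odd degree. Flipping $X_u$ changes $\cut_n$ by the odd integer $\pm\sum_{v\in N(u)}X_v$. Averaging over this flip gives
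$$|\chi(\tfrac12+\beta)|\le\pi|\beta|\,\Ex\Big|\sum_{v\in N(u)}X_v\Big|\le\pi|\beta|\sqrt\Delta .$$
This is $o(1)$ for $|\beta|\le L/\sqrt m$, so the second arc is negligible.
\end{proof}

\section{Proofs of Theorem \ref{thm:edge} and Corollary \ref{cor:ramsey}}\label{sec:edge}

Throughout this section $p$, $C_0$, and $\delta$ are fixed. Write $\xi_u=\mathbf 1\{u\in U\}$, $\bar p=p(1-p)$, $b_u=pd_u$, and $s=s_n$. Then $s^2=\bar p|b|^2+\bar p^2m$ and $\sqrt m\lesssim s\asymp|b|\lesssim m^{3/4}$. Every matrix $B$ below is symmetric with zero diagonal and satisfies $\|B\|_F^2\le2m$. Put
$$\phi_B(\theta):=\Ex[e(\theta Y_B)],\qquad\cD(x):=\sum_u\|xb_u\|^2 .$$

The Weyl inequality confines $\phi_A$ to arcs of length about $1/\sqrt m$ around the rationals. We first show that the linear term shortens each arc to an effective length $1/s$. We then evaluate the contribution of the arc around $0$.

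\subsection{The Effect of the Linear Term}

\begin{lemma}\label{l:lin}
Let $q\ge1$ and $a$ be integers. Suppose that either $B=A$, or $a=0$ and $q=1$. Then
\begin{equation}\label{eq:lin}
|\phi_B(a/q+\beta)|\lesssim\frac{q^2(1+m\beta^2)}{1+\cD(2q\beta)}\qquad(\beta\in\R).
\end{equation}
Moreover, for every interval $J$ of length $1/\sqrt m$,
\begin{equation}\label{eq:J}
\int_J(1+\cD(2q\beta))^{-3/4}\,d\beta\lesssim\frac1s .
\end{equation}
\end{lemma}

\begin{proof}
Let $\theta=a/q+\beta$. Let $X'$ be an independent copy of $X$, and put $\bar X=(X+X')/2$ and $w=b+B\bar X$. Then
$$Y_B(X)-Y_B(X')=\sum_u(X_u-X_u')w_u .$$
Condition on the unordered pairs $\{X_u,X_u'\}$. This determines $w$ and the set $D=\{u:X_u\ne X_u'\}$. The differences $X_u-X_u'$ for $u\in D$ are then independent uniform signs. Hence
$$|\phi_B(\theta)|^2=\Ex\Big[\prod_{u\in D}\cos(2\pi\theta w_u)\Big]\le\Ex\Big[\exp\Big(-\sum_{u\in D}\|2\theta w_u\|^2\Big)\Big].$$

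If $B=A$, then $2w=A(\xi+\xi')$ is an integer vector. So in both cases $\|2\theta w_u\|\ge\|2q\theta w_u\|/q=\|2q\beta w_u\|/q$. Next,
$$\sum_{u\in D}\|2q\beta w_u\|^2\ge\frac12\sum_{u\in D}\|2q\beta b_u\|^2-4q^2\beta^2|B\bar X|^2 .$$
Abbreviate $\cD=\cD(2q\beta)$. We may assume $\cD\ge1$. Each $u$ belongs to $D$ independently with probability $2\bar p$. By Chernoff's bound,
$$\Pr\Big(\sum_{u\in D}\|2q\beta b_u\|^2<\bar p\,\cD\Big)\lesssim\cD^{-2}.$$
Each coordinate of $B\bar X$ is a sum of bounded independent centered variables, so $\Ex|B\bar X|^4\lesssim\|B\|_F^4\lesssim m^2$. By Markov's inequality,
$$\Pr\big(4q^2\beta^2|B\bar X|^2>\bar p\,\cD/4\big)\lesssim q^4\beta^4m^2\cD^{-2}.$$
Outside these two events, the exponential above is at most $\exp(-\bar p\,\cD/(4q^2))\lesssim q^4\cD^{-2}$. This proves \eqref{eq:lin}.

For \eqref{eq:J}, substitute $x=2q\beta$, and cut the range of $x$ into $O(q)$ closed intervals of length at most $1/(2C_0\sqrt m)$. Let $x_0$ minimize $\cD$ on one of them. For $x$ in the same interval we have $|(x-x_0)b_u|\le\frac12$ for all $u$. The triangle inequality then gives
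$$2\sqrt{\cD(x)}\ge\sqrt{\cD(x)}+\sqrt{\cD(x_0)}\ge\sqrt{\cD(x-x_0)}=|x-x_0|\,|b| .$$
So the integral of $(1+\cD(x))^{-3/4}$ over this interval is $O(1/|b|)$. The Jacobian $1/(2q)$ compensates for the number of intervals.
\end{proof}

Summing over intervals $J$, we obtain for every fixed $\e>0$ and all $L\ge0$
\begin{equation}\label{eq:Btail}
\int_{|\beta|\ge L/\sqrt m}|\phi_B(\beta)|\,e^{-\e m\beta^2}\,d\beta\lesssim_\e\frac{e^{-\e L^2/2}}{s}.
\end{equation}

\begin{lemma}\label{l:arcs}
Let $K=4^{56}$. If $\tau_K(G_n)\ge\delta m$ and $m$ is large, then
$$\int_{-1/2}^{1/2}|\phi_A(\theta)|^{7/8}\,d\theta\lesssim\frac1s .$$
\end{lemma}

\begin{proof}
For large $m$ we have $G_n^{(1/3)}=G_n$. The law of $X_u$ has span $1$, so $\omega=1/W$. Proposition \ref{p:weyl}~(1) gives
$$|\phi_A(\theta)|\lesssim\big(W(\theta)^{-1}+m^{-1/24}\big)^{56}.$$
The set where $W(\theta)>m^{1/24}$ therefore contributes $O(m^{-2})=o(1/s)$.

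For the remaining $\theta$, write $\theta=a/q+\beta$ with $W(\theta)=q+\sqrt m|\beta|$. Then $|\phi_A(\theta)|^{1/8}\lesssim W(\theta)^{-7}$. By \eqref{eq:lin}, $|\phi_A(\theta)|^{3/4}\lesssim W(\theta)^3(1+\cD(2q\beta))^{-3/4}$. Multiply these bounds. Sum over $q$, over the $O(q)$ values of $a$, and over the ranges $j\le\sqrt m|\beta|\le j+1$. By \eqref{eq:J}, the total is at most a constant times
$$\frac1s\sum_{q\ge1}q\sum_{j\ge0}(q+j)^{-4}\lesssim\frac1s .\qedhere$$
\end{proof}

\subsection{Gaussian Replacement}

Now assume \eqref{eq:B}, and write $B=B_n$ and $\rho=\rho_n$. Note that
$$\rho^2=\tfrac12\bar p^2(\|A\|_F^2-\|B\|_F^2)\asymp m .$$

\begin{lemma}\label{l:rep}
For every fixed $L$,
$$\sup_{|\beta|\le L/\sqrt m}\big|\phi_A(\beta)-\phi_B(\beta)e^{-2\pi^2\rho^2\beta^2}\big|\to0 .$$
\end{lemma}

\begin{proof}
Let $H=A-B$ and $\eta=\|H\|_{\op}/\sqrt m$, so that $\eta\to0$. Constants in this proof may depend on $L$.

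{\it Case 1: $\cD(\beta)\le\eta^{-1/2}$.} For $t\in[0,1]$, put $B_t=B+tH$, $\gamma=\beta B_t$, and $f=e(\beta Y_{B_t})$. Let $\chi(t)=\Ex[f]$. Let $\partial_u$ denote the value at $\xi_u=1$ minus the value at $\xi_u=0$. For $u\ne v$ we have $\Ex[X_uX_vf]=\bar p^2\,\Ex[\partial_u\partial_vf]$. Hence
$$\chi'(t)=\pi i\beta\bar p^2\sum_{u\ne v}H_{uv}\,\Ex[\partial_u\partial_vf].$$

Put $\epsilon_u=1-2\xi_u$, $y_u=e\big(\epsilon_u(\beta b_u+(\gamma X)_u)\big)$, and $z_u=\epsilon_u(y_u-1)$. Flipping $\xi_u$ multiplies $f$ by $y_u$. Flipping both $\xi_u$ and $\xi_v$ multiplies $f$ by $y_uy_ve(\epsilon_u\epsilon_v\gamma_{uv})$. Therefore
\begin{align*}
\partial_u\partial_vf&=f\,\big[z_uz_v+\epsilon_u\epsilon_vy_uy_v\big(e(\epsilon_u\epsilon_v\gamma_{uv})-1\big)\big]\\
&=f\,\big[z_uz_v+2\pi i\gamma_{uv}+O\big(|\gamma_{uv}|(|z_u|+|z_v|+|\gamma_{uv}|)\big)\big].
\end{align*}
Every row of $H$ has Euclidean norm at most $\|H\|_{\op}$. So after multiplication by $H_{uv}$ and summation, all terms other than $2\pi i\gamma_{uv}$ contribute
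$$O\big(\|H\|_{\op}(|z|^2+|z|\,\|\gamma\|_F+\|\gamma\|_F^2)\big).$$
We have $\|\gamma\|_F\lesssim1$ and $\Ex|z|^2\lesssim\cD(\beta)+\|\gamma\|_F^2$. It follows that
$$\chi'(t)=-2\pi^2\beta^2\bar p^2\tr(HB_t)\,\chi(t)+O\big(\eta(1+\cD(\beta))\big).$$
The coefficient of $\chi(t)$ is bounded, and $\bar p^2\int_0^1\tr(HB_t)\,dt=\rho^2$. Solving this differential equation gives
$$\chi(1)=\chi(0)e^{-2\pi^2\rho^2\beta^2}+O(\eta^{1/2}),$$
as required.

{\it Case 2: $\cD(\beta)>\eta^{-1/2}$.} We show that $\phi_B(\beta)$ is small. The same argument applies to $\phi_A(\beta)$. Let $R$ contain each vertex independently with probability $\e:=\eta^{1/4}$, and obtain $X'$ from $X$ by resampling the coordinates in $R$. Then
$$\Ex\big[(\tfrac12X^\top BX-\tfrac12X'^\top BX')^2\big]\lesssim\e m .$$
So replacing $X$ by $X'$ in the quadratic part of $Y_B$ changes $\phi_B(\beta)$ by $O(\sqrt\e)$. Given $R$ and $X'$, the variables $(X_u)_{u\in R}$ keep their original joint law. Hence, for some $c_2=c_2(p)>0$,
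$$|\phi_B(\beta)|\le\Ex\Big[\prod_{u\in R}|\Ex[e(\beta b_uX_u)]|\Big]+O(\sqrt\e)\le e^{-c_2\e\cD(\beta)}+O(\sqrt\e).$$
This tends to $0$ uniformly, because $\e\cD(\beta)>\eta^{-1/4}$.
\end{proof}

\subsection{Completing the Proofs}

\begin{proof}[Proof of Theorem \ref{thm:edge}]
Part (1) follows from Fourier inversion and Lemma \ref{l:arcs}.

{\it The formula in part $(2)$.} By Weyl's eigenvalue inequality and \eqref{eq:B}, the $K$ largest squared eigenvalues of $A$ sum to at most $\|B\|_F^2+o(m)$. Hence $\tau_K(G_n)\ge\delta m$ for every fixed $K$ and all large $n$. Proposition \ref{p:weyl}~(2) makes the factor $|\phi_A|^{1/8}$ arbitrarily small for $L/\sqrt m\le|\theta|\le\frac12$ when $L$ is large. Together with Lemma \ref{l:arcs}, this gives
\begin{equation}\label{eq:Atail}
\lim_{L\to\infty}\limsup_{n\to\infty}\ s\int_{L/\sqrt m\le|\theta|\le1/2}|\phi_A(\theta)|\,d\theta=0 .
\end{equation}

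For $r\ge1$, define
$$g_r(t):=\Ex[\varphi_{r\rho}(t-Y_B)]=\int_\R\phi_B(\beta)\,e^{-2\pi^2r^2\rho^2\beta^2}e(-\beta t)\,d\beta .$$
Compare $g_1(t)$ with $\Pr(Y_n=t)=\int_{-1/2}^{1/2}\phi_A(\beta)e(-\beta t)\,d\beta$. The ranges $|\beta|\ge L/\sqrt m$ are controlled by \eqref{eq:Btail} and \eqref{eq:Atail}. For $|\beta|\le L/\sqrt m$, the difference of the integrands is uniformly $o(1)$ by Lemma \ref{l:rep}. It is also $O_L((1+\cD(2\beta))^{-1})$ by \eqref{eq:lin}. It is therefore $o(1)\cdot(1+\cD(2\beta))^{-3/4}$, and its integral is $o(1/s)$ by \eqref{eq:J}. This proves \eqref{eq:formula}.

{\it The two-sided bound in part $(2)$.} By \eqref{eq:Btail}, $g_r\lesssim1/s$ uniformly in $r\ge1$. It remains to show that $g_1(t)\gtrsim1/s$ for $|t-p^2m|\le as$. By passing to subsequences, we may assume that $s/\sqrt m$ is bounded or tends to infinity.

If it is bounded, Chebyshev's inequality gives $\Pr(|Y_B-p^2m|\le2s)\ge\frac34$. So $g_1(t)\ge\frac34\varphi_\rho((a+2)s)\gtrsim1/s$.

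If it tends to infinity, then $(Y_B-p^2m)/s$ is asymptotically $N(0,1)$. Indeed, the quadratic part is negligible and $\max_ub_u=o(s)$. Let $\beta_0=1/(4C_0\sqrt m)$. For $|\beta|\le\beta_0$ we have $\cD(2\beta)=4\beta^2|b|^2$, so \eqref{eq:lin} gives $|\phi_B(\beta)|\lesssim(1+s^2\beta^2)^{-1}$. By dominated convergence, for fixed $r$ this range contributes $\varphi_s(t-p^2m)+o(1/s)$ to $g_r(t)$. By \eqref{eq:Btail}, the range $|\beta|>\beta_0$ contributes
$$O\big(e^{-\pi^2r^2\rho^2\beta_0^2}/s\big),$$
and $\rho\beta_0\asymp1$. Hence $g_r(t)\gtrsim1/s$ for a sufficiently large constant $r$.

To pass from $g_r$ to $g_1$, consider the cases $|x|\le N\rho$ and $|x|>N\rho$ separately. This gives
$$\varphi_{r\rho}(x)\le e^{N^2/2}\varphi_\rho(x)+2e^{-3N^2/(8r^2)}\varphi_{2r\rho}(x).$$
Thus $g_r\le e^{N^2/2}g_1+O(e^{-3N^2/(8r^2)}/s)$. Taking $N$ to be a large constant shows that $g_1(t)\gtrsim1/s$.

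{\it Part $(3)$.} Since $\|A\|_{\op}\le\Delta=o(\sqrt m)$, part (2) applies with $B=0$. Then $g_1$ is the density of $p^2m+\sum_ub_uX_u+\rho Z$, where $Z$ is an independent standard Gaussian. This variable has variance $s^2$, and it is asymptotically normal because $\max_ub_u=o(s)$. For fixed $L$ and large $n$ we have $\cD(2\beta)=4\beta^2|b|^2$ on $|\beta|\le L/\sqrt m$. Dominated convergence on this range, based on \eqref{eq:lin}, together with \eqref{eq:Btail} gives $g_1(t)=\varphi_s(t-p^2m)+o(1/s)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ramsey}]
By Lemma \ref{l:ramsey}, $m\asymp n^2$. Hence $\Delta\lesssim\sqrt m$ and $s_n\asymp n^{3/2}$. By the same lemma, there is a sequence $K_n\to\infty$ with $\tau_{K_n}(G_n)\ge\delta n^2$.

Let $A'$ be the part of the spectral decomposition of $A$ that corresponds to $\lambda_1,\ldots,\lambda_{K_n}$. Obtain $B_n$ from $A'$ by deleting the diagonal. The rows of $A'$ are orthogonal projections of the rows of $A$, so $|A'_{uu}|\le\sqrt n$. Therefore
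$$\|A-B_n\|_{\op}\le\sqrt{2m/K_n}+\sqrt n=o(\sqrt m),\qquad\|B_n\|_F^2\le2m-\delta n^2\le(1-\delta)\|A\|_F^2 .\qedhere$$
\end{proof}

\section{Conclusion and Future Directions}\label{sec:open}

We have shown that the weak limit of a quadratic chaos on a graph determines its local behavior, apart from the obstructions caused by bounded rank and by degrees of size $m^{1-o(1)}$. In the case of bounded rank, we expect a local theorem with a singular series, as for the representation of integers by quadratic forms. The values of $K$ obtained here are very large. The theory of quadratic forms suggests that a small absolute constant should suffice in Theorem \ref{thm:anti}, but we have not proved this.

Our local theorems come without error rates, and the triangular argument of Section \ref{sec:tri} uses that the coefficients are $0$ or $1$. The main remaining problem is to treat homogeneous sums of order at least $3$. The decoupling and sampling steps have natural analogues for hypergraphs, but a substitute for the triangular argument is needed.

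\appendix

\section{Proofs of Technical Lemmas}\label{sec:app}

\begin{proof}[Proof of Lemma \ref{l:one}]
(1) We first claim that
\begin{equation}\label{eq:A1}
\Ex\big[1-e^{-N\psi(y\tX)}\big]\gtrsim\min\{1,Ny^2\}\qquad(y\in I).
\end{equation}
Choose a compact subset of $(0,\infty)$ that contains $|\tX|$ with positive probability. On this event, \eqref{eq:nu} gives $\psi(y\tX)\gtrsim y^2$ for all $|y|\le y_0$, where $y_0>0$ is a small constant. This proves \eqref{eq:A1} for $|y|\le y_0$. For the other $y\in I$, the left side is at least its value at $N=1$, which is continuous and positive because $I$ is admissible.

Let $j\ge1$ be the largest integer with $j\le\sqrt w$ and $j|\theta|\le M$. Put $y=j\theta$, so that $|y|\ge\frac12\min\{\sqrt w|\theta|,M\}$. By \eqref{eq:psi} and $\psi\le1$,
$$e^{-w\psi(x)}\le e^{-\psi(jx)}\le1-\tfrac12\psi(jx).$$
Also, since $Z_N$ has characteristic function $|\widehat F|^{2N}$,
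$$\Ex[\psi(yZ_N+jz)]=\Ex\big[1-\cos(2\pi jz\tX)\,|\widehat F(y\tX)|^{2N}\big]\ge\Ex\big[1-e^{-N\psi(y\tX)}\big].$$
Together with \eqref{eq:A1}, these give $1-\Theta(\theta;w,N)\gtrsim\min\{1,wN\theta^2\}$, which proves (1).

(2) This is the usual estimate for a bilinear Weyl sum (compare \cite[Chapter 2]{Vau}). Put $P=\sqrt{c_0w}$ and $P'=\sqrt{c_0N}$. Then $P,P'\gtrsim m^{c/4}$ and $PP'\gtrsim\sqrt m$. By \eqref{eq:nu} and Jensen's inequality,
$$e^{-w\psi(x)}\le\int e^{-P^2\|\zeta x\|^2}\nu(d\zeta),\qquad|\widehat F(x)|^{2N}\le\int e^{-P'^2\|\zeta'x\|^2}\nu(d\zeta').$$
By Poisson summation,
$$e^{-P^2\|x\|^2}\le\sum_{l\in\Z}e^{-P^2(x+l)^2}=\frac{\sqrt\pi}P\sum_{j\in\Z}e^{-\pi^2j^2/P^2}e(jx).$$
Combining these facts gives
$$\Theta(\theta;w,N)\lesssim\iint\frac1P\sum_{j\in\Z}e^{-\pi^2j^2/P^2}e^{-P'^2\|j\zeta\zeta'\theta\|^2}\,\nu(d\zeta)\,\nu(d\zeta').$$
Cut $\Z$ into blocks of $\lceil P\rceil$ consecutive integers. It is enough to show that for each block $J$ and each $\alpha\in\R$,
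\begin{equation}\label{eq:A2}
\Sigma:=\frac1P\sum_{j\in J}e^{-P'^2\|j\alpha\|^2}\lesssim\frac1{W(\alpha)}+m^{-c/8}.
\end{equation}

By Dirichlet's theorem, $\alpha=a/q+\beta$ with $\gcd(a,q)=1$, $q\le m^{c/8}$, and $q|\beta|\le m^{-c/8}$. For large $m$ we have $q\le\min\{P,P'\}$. We use twice that the sum of $e^{-P'^2\|x\|^2}$ over points that are $\eta$-separated modulo $1$ is $O(1+1/(\eta P'))$.

First suppose $q\ge2$. For $1\le i\le q/2$ we have $\|i\alpha\|\ge1/(2q)$. So $J$ splits into $O(P/q)$ runs, on each of which the points $j\alpha$ are $1/(2q)$-separated. Hence $\Sigma\lesssim1/q$. This bound is trivial for $q=1$.

Next suppose $\beta\ne0$. Along a residue class modulo $q$, the points $j\alpha$ advance by steps of $q\beta$ modulo $1$. Each class therefore splits into $O(1+P|\beta|)$ runs that are $q|\beta|$-separated. Hence
$$\Sigma\lesssim\frac qP(1+P|\beta|)\Big(1+\frac1{q|\beta|P'}\Big)=\frac qP+q|\beta|+\frac1{P'}+\frac1{PP'|\beta|}\lesssim m^{-c/8}+\frac1{\sqrt m|\beta|}.$$
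The two bounds together give $\Sigma\lesssim(q+\sqrt m|\beta|)^{-1}+m^{-c/8}$, which implies \eqref{eq:A2}.
\end{proof}

The last lemma says that Ramsey graphs are far from low rank. A statement of this kind also appears in \cite{KSSS}. We need a constant that does not depend on the rank.

\begin{lemma}\label{l:ramsey}
For every $C$ there is a $\delta>0$ with the following property. For every $K$, all $C$-Ramsey graphs $G$ on $n\ge n_0(C,K)$ vertices satisfy $\tau_K(G)\ge\delta n^2$. In particular, they have at least $\delta n^2/2$ edges.
\end{lemma}

\begin{proof}
By the theorem of Erd\H os and Szemer\'edi \cite{ES}, there is an $\e\in(0,\frac12)$ such that every sufficiently large $2C$-Ramsey graph has edge density in $[\e,1-\e]$. This applies to every induced subgraph of $G$ with at least $\sqrt n$ vertices. Put $r=\lceil4/\e\rceil$, $R=4^r$, and $\delta=\e/(512R^2)$. Suppose that $\tau_K(G)<\delta n^2$.

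The rows of the best rank $K$ approximation to $A$ lie in a $K$-dimensional ball of radius $\sqrt n$. Cover this ball by $N=N(K,\delta)$ balls of radius $\sqrt{\delta n}$, and partition the vertices accordingly. Let $\Pi$ be the orthogonal projection onto the vectors that are constant on each part. Then $\|A-\Pi A\|_F\le2\sqrt\delta\,n$. By symmetry of $A$, it follows that $\|A-\Pi A\Pi\|_F\le4\sqrt\delta\,n$.

The entry $g_{uv}$ of $\Pi A\Pi$ is the edge density between the parts containing $u$ and $v$. Since $A$ has entries $0$ and $1$,
$$\sum_{u,v}g_{uv}(1-g_{uv})=\|A-\Pi A\Pi\|_F^2\le16\delta n^2 .$$

Choose $R$ independent uniform vertices. A given pair of them has $g_{uv}\in[\e/4,1-\e/4]$ with probability at most $128\delta/\e=1/(4R^2)$. A given one of them lies in a part of size less than $n/(4RN)$ with probability at most $1/(4R)$. So there is an outcome in which none of these events occurs. By Ramsey's theorem, there are $r$ of the chosen vertices whose pairwise values $g_{uv}$ are all below $\e/4$, or all above $1-\e/4$.

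Choose disjoint random sets of size $\lceil\sqrt n\rceil$, one from the part of each of these $r$ vertices. In the first case, the expected edge density of their union is at most $\e/4+1/r+o(1)<\e$. In the second case it exceeds $1-\e$. Both are impossible for large $n$.
\end{proof}

\end{document}
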